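\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title[Fermi acceleration of almost every orbit]
{Fermi acceleration of almost every orbit\\ in many-ball ping pongs and moving polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{exm}[lem]{Example}

\begin{document}
\begin{abstract}
We consider any number of elastic balls of arbitrary masses on a line, between a fixed wall and
a wall whose motion is piecewise linear. We prove that the energy is unbounded for almost every
initial condition, and we give an explicit rate. The motion need not be periodic: it is enough
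that its corners have bounded density and that its mean speed does not tend to zero. In any
dimension, we show that a periodically moving polyhedral container either is at rest in some
inertial frame, or drives almost every orbit to arbitrarily high energy. Almost every orbit is
also unbounded for a gas of convex polyhedra under a piston, and for a generic $C^1$ ping pong
with any number of balls.
\end{abstract}
\maketitle

\section{History and introduction}
In this paper we study the growth of energy in mechanical systems driven by a moving wall.
Fermi \cite{F} suggested that cosmic rays gain their energy in collisions with moving clouds.
To test this idea, Ulam \cite{U} simulated a ball between a fixed wall and a wall with a
piecewise linear periodic motion, expecting the energy to grow. For sufficiently smooth periodic
motions KAM theory rules this out \cite{LL,P}. For Ulam's own wall, Zharnitsky \cite{Z} found a
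null set of orbits whose energy tends to infinity. Dong and Zhou \cite{DZ} showed that such
escaping orbits form a null set for a resonant family of walls which includes Ulam's.

De Simoi and Dolgopyat \cite{dSD1} described the high energy dynamics for walls with one velocity
jump per period. In their hyperbolic regime escaping orbits have zero measure, and they expected
a positive measure of orbits to be unbounded nevertheless. Later they proved ergodicity for a
class of dispersing walls \cite{dSD2}, where almost every orbit is therefore unbounded. The paper
\cite{dSD1} closes with a call for a general theory of piecewise smooth near integrable systems.

All these works concern one ball and a periodic wall, and they rest on a two dimensional normal
form. With more degrees of freedom, Gelfreich and Turaev \cite{GT} constructed individual
accelerating orbits by shadowing hyperbolic orbits of the frozen billiard. Large sets of
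accelerating orbits are known in special billiards with moving slits, which reduce to one ball
systems (see \cite{KZ}). In general, however, the description of typical orbits is based on
averaging heuristics and numerical experiments (see \cite{GRT}).

Our main result is that flat walls moving at piecewise constant velocities accelerate
\emph{almost every} orbit, for any number of interacting particles. We need neither
hyperbolicity nor any arithmetic condition, and for balls on a line we do not need periodicity.
The reason is as follows. Consider the orbits which stay slow for a very long time as a fluid. We
show that the density and the momentum of this fluid are almost independent of position. But a
uniform fluid cannot be at rest at one wall and follow the motion of another. Hence there is
almost no fluid.

The closest earlier argument is the recent proof of ergodicity for irrational triangles
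\cite{OAI}, which builds on work of Forni and Moll \cite{FM}. We take three ideas from it: to
smooth in position only, to work with long orbit segments which keep clear of the corners, and to
bound the gradient of a velocity average by $\|Xu\|\,\|\nabla_xu\|$, where $X$ generates the
flow. That proof treats a static planar table, by means of Fourier series in the direction of
motion and two weak limits. Here the Fourier series are replaced by a Morawetz type multiplier,
which commutes with reflections in moving walls in every dimension. Jabin, Lin and Tadmor
\cite{JLT} used such a multiplier in free space to prove velocity averaging lemmas in the sense of
\cite{GLPS}. The weak limits are replaced by a logarithmic cutoff and a choice of scale. This
gives an estimate in finite time, which is why periodicity can be dropped.

\section{Results.}
Let $N\ge1$ point masses $m_1,\dots,m_N>0$ have positions $0\le x_1\le\dots\le x_N\le\ell(t)$.
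They move freely and collide elastically with each other and with two infinitely heavy walls at
$0$ and $\ell(t)$. Let $E$ be the total kinetic energy and write $|v|=\sqrt{2E}$.

We call $\ell:[0,\infty)\to\R$ a \emph{zigzag} if it is Lipschitz, bounded above and away from
zero, and piecewise linear with at most $C(1+T)$ corners in $[0,T]$. A trajectory is
\emph{regular} if its collisions occur one at a time, do not accumulate, and do not involve the
moving wall at a corner. Denote by
\[
Z(R,T)=\{\text{initial conditions whose trajectory is regular on $[0,T]$, with $|v|\le R$}\}
\]
the set of \emph{slow orbits}, and by $V(T)=T^{-1}\int_0^T|\dot\ell|\,dt$ the mean speed of the
wall. Initial conditions are taken at $t=0$, and $\mes$ is Lebesgue measure.

\begin{thm}\label{t_balls}
Let $\ell$ be a zigzag, and let $N$ and the masses be arbitrary. Almost every trajectory is
regular for all $t\ge0$, and there are $C,T_0$ such that
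\begin{equation}\label{e_main}
V(T)\,\mes Z(R,T)\le\frac{C R^{N+3/2}}{\sqrt{\ln\ln T}}\qquad\text{for all }R\ge1,\ T\ge T_0.
\end{equation}
Consequently, for almost every initial condition:
\begin{enumerate}[(a)]
\item if $\limsup_{T\to\infty}V(T)>0$, then $\limsup_{t\to\infty}E(t)=\infty$;
\item if $\liminf_{T\to\infty}V(T)>0$ and $0<\gamma<2/(2N+3)$, then
$\max_{t\le T}E(t)\ge(\ln\ln T)^\gamma$ for all large $T$.
\end{enumerate}
\end{thm}
The theorem covers every nonconstant periodic zigzag. It also covers, for instance, a wall which
moves at unit speed within $[1,2]$ and turns at arbitrary moments at least $1/10$ apart.

We pass to general containers. Let $\E$ be $\R^n$ or a flat $n$-torus. A \emph{periodic polyhedral
container} is an open set $\Omega\subset\R\times\E$ with the following properties: it is the
interior of its closure, it is invariant under $t\mapsto t+1$, the set
$\overline\Omega\cap\{0\le t\le1\}$ is a finite union of compact convex polytopes, and no face of
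$\partial\Omega$ lies in a hyperplane $t=\text{const}$. Here we fix a periodic triangulation of
$\partial\Omega$ and call its $n$-dimensional simplices \emph{faces}. The table at time $t$ is
$Q_t=\{x:(t,x)\in\Omega\}$. Each face has an equation $\nu\cdot x=ct+b$, where $\nu$ is the outer
unit normal and $c$ is the normal velocity. A particle is reflected in it by the rule
\begin{equation}\label{e_reflect}
v\mapsto v-2(\nu\cdot v-c)\nu .
\end{equation}
Regular trajectories are those which avoid the simplices of lower dimension, and $Z(R,T)$ is
defined as before.

A part of $\Omega$ is \emph{inertial} if there is $w\in\R^n$ such that $\nu\cdot w=c$ on all its
faces. This means that it is at rest in the frame moving with velocity $w$. If $\Omega$ is
inertial then \eqref{e_reflect} preserves $|v-w|$, so all orbits are bounded. This is the only
obstruction to acceleration.

\begin{thm}\label{t_poly}
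Let $\Omega$ be a periodic polyhedral container with $\Omega\cap\{0<t<1\}$ connected. If $\Omega$
is not inertial, then the speed is unbounded along almost every trajectory, and there are $C,T_0$
such that
\begin{equation}\label{e_poly}
\mes Z(R,T)\le\frac{C R^{n+5/2}}{\sqrt{\ln\ln T}}\qquad\text{for all }R\ge1,\ T\ge T_0.
\end{equation}
Without connectedness, the same holds if for some open interval $I\subset(0,1)$ no component of
$\Omega\cap\{t\in I\}$ is inertial.
\end{thm}
We allow containers which crush the particle, and then the speed may blow up in finite time.
Lemma \ref{l_blow} gives a simple condition which excludes this.

\begin{exm}
Put two convex polygons in disjoint horizontal strips of $\R^2/\mathbb Z^2$. Keep one at rest and
move the other with velocity $(1,0)$. The first forces $w=0$ and the second forces $w=(1,0)$, so
almost every orbit is unbounded. This is a deterministic version of Fermi's clouds, in which the
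motion has no corners at all.
\end{exm}

Next consider a gas in the box $[0,\ell(t)]\times[0,1]^{d-1}$, $d\ge2$. Its molecules are convex
bodies $K_1,\dots,K_N$ of arbitrary masses, which translate without rotating. Collisions are
elastic, with momentum exchanged along the normal to the plane separating the two bodies.

\begin{thm}\label{t_gas}
If the molecules are polytopes and $\ell$ is a nonconstant periodic zigzag, then the energy of the
gas is unbounded for almost every initial condition.
\end{thm}

Finally, the conclusion passes from flat objects to generic $C^1$ ones.

\begin{thm}\label{t_generic}
Fix $N$ and the masses. The energy is unbounded for almost every initial condition
\begin{enumerate}[(a)]
\item for $N$ balls on a line, if $\ell$ belongs to a residual subset of
$C^1(\R/\mathbb Z,(0,\infty))$;
\item for the gas driven by a given nonconstant periodic zigzag, if $(K_1,\dots,K_N)$ belongs to
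a set of tuples of strictly convex $C^1$ bodies which is residual in the Hausdorff metric.
\end{enumerate}
\end{thm}

\section{The flow in a flat container}
We treat Theorems \ref{t_balls} and \ref{t_poly} together. Write $q=(t,x)$ and $z=(q,v)$. Let
$\Omega\subset\R\times\E$ be an open set with bounded projection to $\E$, and let
$\cS\subset\partial\Omega$ be closed. Put
\[
\Omega_T=\Omega\cap\{0<t<T\},\qquad \rho(z)=\rho(q)=\min(1,\dist(q,\cS)).
\]
We say that $\Omega$ is \emph{flat}, with singular set $\cS$, if there is $L\ge1$ such that:
\begin{enumerate}
\item[(F1)] for $q\in\overline\Omega\setminus\cS$, the open ball of radius $\rho(q)/L$ about $q$
is Euclidean, and either it lies in $\Omega$, or within it $\Omega$ coincides with a half-space
$\{\nu\cdot x<ct+b\}$, where $|\nu|=1$ and $|c|\le L$;
\item[(F2)] for $T\ge1$ and $0<s\le1$, the parts of $\Omega_T$ within distance $s$ of
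$\partial\Omega$ and of $\cS$ have volumes at most $LsT$ and $Ls^2T$ respectively.
\end{enumerate}
Below $C$ denotes constants which depend only on the container.

\begin{lem}\label{l_flat}
The systems of Theorems \ref{t_balls} and \ref{t_poly} are billiards in flat containers.
\end{lem}
\begin{proof}
For a periodic polyhedral container let $\cS$ be the $(n-1)$-skeleton of $\partial\Omega$. Then
(F2) is clear. In the universal cover, disjoint faces are at distance at least $1/C$, while
distinct intersecting faces $F,F'$ satisfy $F\cap F'\subset\cS$ and
$\dist(q,F\cap F')\le C(\dist(q,F)+\dist(q,F'))$. So for large $L$ the ball in (F1) meets at most
one face and misses its relative boundary. Since $\Omega$ is the interior of its closure, it
occupies exactly one side of this face.

For balls on a line, extend $\ell$ by a constant to $t<0$. In the coordinates $\sqrt{m_i}\,x_i$
the energy is $|v|^2/2$ and all collisions obey \eqref{e_reflect}, with $n=N$. The container is
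the set where the gaps $g_0=x_1$, $g_i=x_{i+1}-x_i$, $g_N=\ell(t)-x_N$ are positive. Let $\cS$
consist of the points of $\overline\Omega$ where two gaps vanish, or where $g_N=0$ and $t$ is a
corner.

Let $q\in\overline\Omega$ and let $s$ be small. If two gaps are $O(s)$ at $q$, then $N\ge2$, and
transferring their lengths to a third gap shows that $\dist(q,\cS)=O(s)$. Likewise
$\dist(q,\cS)=O(s)$ if $g_N=O(s)$ and $t$ is within $s$ of a corner. So for large $L$ at most one
gap has a zero in the ball of (F1), and this gap is affine there. This proves (F1). Conversely,
one of these two alternatives holds at each point within $s$ of $\cS$, and some gap is $O(s)$ at
each point within $s$ of $\partial\Omega$. As there are $O(T)$ corners, (F2) follows.
\end{proof}

Fix a flat container and put $K=4L^2$. The \emph{chart} at $q$ is the ball of radius $\rho(q)/K$
about $q$. If it meets the wall $\nu\cdot x=ct+b$, let $O$ be the linear reflection in $\nu^\perp$
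and set
\begin{equation}\label{e_sigma}
\sigma(t,x,v)=(t,\ Ox+2(ct+b)\nu,\ Ov+2c\nu).
\end{equation}
The \emph{folding map} $\pi$ is the identity over the part of the chart in $\overline\Omega$, and
is $\sigma$ over the rest. Since $1+2\sqrt{1+L^2}<4L$, the folded points stay in the ball of (F1)
and hence lie over $\overline\Omega$. Over the wall we identify $z$ with $\sigma z$. The map $\pi$
takes straight lines $(t+\tau,x+\tau v,v)$ to billiard trajectories, and it does not increase the
distance between simultaneous positions. We call $u\circ\pi$ the \emph{unfolding} of a function
$u$.

Thus the flow $\Phi^\tau$ along regular trajectories (those which avoid $\cS$) is generated in
charts by
\[
X=\partial_t+v\cdot\nabla_x .
\]
It preserves $dx\,dv$ between time slices, and therefore also $dt\,dx\,dv$.

\begin{lem}\label{l_regular}
For almost every initial condition, the maximal regular trajectory is defined for all $t\ge0$ or
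has unbounded speed.
\end{lem}
\begin{proof}
For an integer $R\ge1$ let $Y$ be the set of initial conditions whose maximal regular trajectory
has speed at most $R$ and ends at a time in $[1/R,R]$. The point $q$ has a limit at that time.
This limit is in $\cS$, since otherwise a chart would continue the trajectory. As $q$ moves with
speed at most $2R$, for small $s$ the trajectory spends time at least $s/2R$ in $\{\rho\le s\}$.
By invariance of the measure and (F2), $(s/2R)\mes Y\le CR^{n+1}s^2$. Let $s\to0$.
\end{proof}

\begin{lem}\label{l_blow}
Suppose that a bounded Lipschitz field $\beta:\overline\Omega\to\R^n$ satisfies
$\beta\cdot\nu\ge-c$ on the walls. Then $E(t)\le Ce^{Ct}(1+E(0))$ on regular trajectories. This
applies to balls on a line, for every zigzag and for every positive periodic $C^1$ function $\ell$.
\end{lem}
\begin{proof}
At a collision $\nu\cdot v-c>0$, and $E+\beta\cdot v$ changes by
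$-2(\nu\cdot v-c)(c+\beta\cdot\nu)\le0$. Between collisions its derivative is at most $C(1+E)$.
Now apply Gronwall's inequality. For balls on a line take $\beta=x\sup|\dot\ell|/\inf\ell$; this
field is tangent to the fixed walls. Flatness played no role.
\end{proof}

\section{Slow orbits. Uniformity of the current.}
\subsection{Plan of the proof.}
The goal of this section is the following statement. In it $\mu$ and $p$ should be thought of as
the density and the momentum of the fluid of slow orbits. Norms without a subscript are $L^2$
norms over $\Omega_T$ or $\Omega_T\times\R^n$.

\begin{prp}\label{p_current}
Let $\Omega$ be flat. There are $C,T_0$ such that for $R\ge1$ and $T\ge T_0$ there is a field
$j=(\mu,p):\Omega_T\to[0,\infty)\times\R^n$, vanishing near $\cS$ and locally Lipschitz up to the
boundary, with the following properties, where $M=\frac14\ln\ln T$:
\begin{enumerate}[(a)]
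\item $\nu\cdot p=c\mu$ on the walls;
\item $\displaystyle\int_0^T\Big|\int_{Q_t}\mu\,dx-\mes Z(R,T)\Big|\,dt\le CR^{n+1}T/M$;
\item $\|\nabla_xj\|^2\le CR^{2n+3}T/M$ and $\|\partial_tj\|^2\le CR^{2n+5}T/M$.
\end{enumerate}
\end{prp}

Call a bounded real function $u$ on $\Omega_T\times\R^n$ \emph{admissible} if it vanishes for
large $|v|$, for small $\rho$ and for $t$ near $0$ and $T$, and if near each point of
$\overline\Omega\setminus\cS$ its unfolding has bounded distributional derivatives in $t$ and $x$.
No regularity in $v$ is required. We use two lemmas.

\begin{lem}[Averaging lemma]\label{l_average}
If $u$ is admissible and $\psi\in C_c^\infty(\R^n)$, then
\[
\Big\|\nabla_x\int u\,\psi(v)\,dv\Big\|^2\le2\|\psi\|_{H^{3/2}}^2\,\|Xu\|\,\|\nabla_xu\| .
\]
\end{lem}

\begin{lem}[Approximation lemma]\label{l_approx}
For $R\ge1$ and $T\ge T_0$ there are a number $a\ge1$ and an admissible $u\ge0$, supported in
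$|v|\le R+2L$, such that
\begin{gather}
\|Xu\|^2\le\frac1a\cdot\frac{CR^{n+1}T}{M},\qquad
\|\nabla_xu\|^2\le a\cdot\frac{CR^{n+1}T}{M},\label{e_norms}\\
\int_0^T\Big|\iint u\,dx\,dv-\mes Z(R,T)\Big|\,dt\le\frac{CR^{n+1}T}{M}.\label{e_mass}
\end{gather}
\end{lem}
The number $a$ will be very large, but it cancels in the product $\|Xu\|\,\|\nabla_xu\|$.

\begin{proof}[Proof of Proposition \ref{p_current}]
Take $u$ from Lemma \ref{l_approx} and put $j=\int(1,v)\,u\,dv$. The same integral of the
unfolding is Lipschitz across the wall. Since the unfolding is $\sigma$-invariant, on the wall we
get $p=Op+2c\mu\nu$, which is (a). Part (b) is \eqref{e_mass}.

On the support of $u$, a monomial in $v$ of degree at most $k\le2$ agrees with some
$\psi\in C_c^\infty$ with $\|\psi\|^2_{H^{3/2}}\le CR^{n+2k}$. So Lemma \ref{l_average} with $k=1$
gives the first bound in (c). For the second, write
\[
\partial_tj=\int(1,v)\,Xu\,dv-\sum_i\partial_{x_i}\int v_i\,(1,v)\,u\,dv .
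\]
The first term has squared norm at most $CR^{n+2}\|Xu\|^2$. To the others apply Lemma
\ref{l_average} with $k=2$.
\end{proof}

Lemma \ref{l_average} is proved in section \ref{ss_average} and Lemma \ref{l_approx} in sections
\ref{ss_smooth}--\ref{ss_cutoff}.

\subsection{The averaging lemma.}\label{ss_average}
Let $(\omega,\xi,\eta)$ be the Fourier variables dual to $(t,x,v)$, and let $D=-i\nabla$. Put
$\langle\eta\rangle=\sqrt{1+|\eta|^2}$ and $G(\eta)=\eta/\langle\eta\rangle$. Then
\begin{equation}\label{e_G}
|G|\le1,\qquad
G'(\eta)=\langle\eta\rangle^{-1}\big(\mathrm{Id}-G\otimes G\big)\ge\langle\eta\rangle^{-3}\,\mathrm{Id}.
\end{equation}
Consider the operator $A=G(D_v)\cdot D_x$ and the form
\[
\cB(u,w)=\langle G'(D_v)\nabla_xu,\nabla_xw\rangle-\langle Xu,Aw\rangle-\langle Au,Xw\rangle .
\]
All operators here are local in $q$. We claim that $\cB(u,u)=0$ for admissible $u$.

First let $u,w$ be functions on all of $\R^{1+n}\times\R^n$, with bounded support in $v$, which
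are in $L^2$ together with their first derivatives in $q$. We have
$\widehat{Xu}=(i\omega-\xi\cdot\nabla_\eta)\hat u$. By Plancherel's theorem and an integration by
parts in $\eta$,
\[
\langle Xu,Aw\rangle+\langle Au,Xw\rangle
=-\int(\xi\cdot G)\ \xi\cdot\nabla_\eta\big(\hat u\,\overline{\hat w}\big)
=\int(\xi\cdot G'\xi)\,\hat u\,\overline{\hat w}.
\]
So $\cB(u,w)=0$ in free space.

Next, let $\sigma$ be as in \eqref{e_sigma}. Composition with $\sigma$ commutes with $X$. Since
Fourier multipliers commute with translations and $G(O\eta)=OG(\eta)$, we also have
\begin{gather*}
\nabla_x(u\circ\sigma)=O\,(\nabla_xu)\circ\sigma,\qquad
G(D_v)(u\circ\sigma)=O\,(G(D_v)u)\circ\sigma,\\
G'(D_v)(u\circ\sigma)=O\,\big((G'(D_v)u)\circ\sigma\big)\,O .
\end{gather*}
Thus the integrand of $\cB(u,w)$ is $\sigma$-invariant whenever $u$ and $w$ are. Moreover $\sigma$
preserves volume.

Now let $u$ be admissible. Take a finite partition of unity $\{\varphi_\alpha(q)\}$ on the
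projection of its support, each $\varphi_\alpha$ being supported in a ball inside $\Omega$ or in a
very small ball centered on $\partial\Omega\setminus\cS$. In the first case
$\cB(u,\varphi_\alpha u)=0$ by the free space identity, applied after cutting off $u$ away from the
support of $\varphi_\alpha$. In the second case the unfolding of $\varphi_\alpha$ is Lipschitz, and
$\cB(u,\varphi_\alpha u)$ is one half of the free space form of the unfoldings, so it vanishes
too. Summing over $\alpha$ proves the claim.

By the claim and \eqref{e_G},
\[
\|\langle D_v\rangle^{-3/2}\nabla_xu\|^2\le2\|Xu\|\,\|Au\|\le2\|Xu\|\,\|\nabla_xu\|.
\]
Lemma \ref{l_average} follows by the Cauchy--Schwarz inequality in $v$. \qed

\subsection{Smoothing and the choice of scale.}\label{ss_smooth}
From now on $T$ is large, in a way which does not depend on $R$. Let $Z=Z(R,T)$. Let $W$ be the
set of points $(t,x,v)$, $0<t<T$, on the trajectories starting in $Z$, and let $f=1_W$. Every time
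slice of $W$ has measure $\mes Z\le CR^n$.

Fix a smooth radial probability density $\kappa$ supported in the unit ball of $\R^n$, and put
$\kappa_r(y)=r^{-n}\kappa(y/r)$. If $z=(t,x,v)$ and the point $(t,x+y)$ is in the chart at
$(t,x)$, write $z\oplus y=\pi(t,x+y,v)$. Define
\[
S_rg(z)=\int g(z\oplus y)\,\kappa_r(y)\,dy\quad\text{if }\rho(z)>Kr,
\]
and $S_rg(z)=0$ otherwise. Define $\bar S_r$ in the same way from the uniform density on the unit
ball. The kernels are radial, so near any point with $\rho>Kr$ the unfolding of $S_rg$ is the
convolution in $x$ of the unfolding of $g$. In particular $S_r$ commutes with $X$ there.

Put $s_0=(8K+4)r$. If $g$ is bounded, has bounded support in $v$, and vanishes where $\rho<s_0$,
then
\begin{equation}\label{e_contract}
\iint S_rg\,dx\,dv=\iint g\,dx\,dv\ \text{ for each }t,\qquad \|S_rg\|\le\|g\|,
\end{equation}
and the same holds for $\bar S_r$. For the equality we may fix $t$ and suppose, by linearity, that
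$g$ is supported over a ball of radius $r$ whose center has $\rho\ge s_0$. Everything then takes
place in one chart. If this chart meets a wall, extend $g$ to the whole space by
$\sigma$-symmetry. Convolution preserves both the symmetry and the integral, which gives the
equality. The inequality follows from it and from $(S_rg)^2\le S_r(g^2)$.

\begin{lem}\label{l_scale}
There is $r\in[T^{-1/3},T^{-1/4}]$ such that
\[
\int_{\rho>Kr}|\nabla_xS_rf|^2\le\frac{CR^nT}{r^2\ln T}.
\]
\end{lem}
\begin{proof}
Extend $f$ by zero to all $x\in\E$. The sum $\sum_{k\in\mathbb Z}|2^k\xi|^2|\hat\kappa(2^k\xi)|^2$
is bounded uniformly in $\xi$. Hence
\[
\sum_{r\in2^{\mathbb Z}}r^2\|\nabla_x(f*\kappa_r)\|^2\le C\|f\|^2\le CR^nT .
\]
Our interval contains at least $C^{-1}\ln T$ powers of $2$, so for one of them $f*\kappa_r$
satisfies the required bound. Now $S_rf=f*\kappa_r$ at distance more than $r$ from
$\partial\Omega$. In the remaining layer $|\nabla_xS_rf|\le C/r$, and $S_rf=0$ for $|v|>R+2L$. By
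(F2) the layer contributes at most $CR^nT/r$. This is enough, because $r\le C/\ln T$.
\end{proof}

We fix this $r$ and define
\begin{equation}\label{e_param}
a=\frac{M}{r^2\ln T},\qquad s_1=e^Ms_0 .
\end{equation}
Recall that $e^{4M}=\ln T$. For large $T$ we have $M\ge1$, $a\ge1$, $aM\le T$ and $s_1\le1/8$.

\subsection{The clearance of an orbit.}
For $z=(t,x,v)\in W$ put
\[
\delta(z)=\inf\big\{\rho(\Phi^\tau z)+|\tau|/a\ :\ 0<t+\tau<T\big\}.
\]
Clearly $\delta\le\rho$, and $\delta$ is Lipschitz along trajectories with constant $1/a$. We need
to know that $\delta$ is rarely small, and that it is almost the same on parallel trajectories.

\begin{lem}\label{l_clear}\ 
\begin{enumerate}[(a)]
\item For $0<s\le1/2$ we have $\mes\{z\in W:\delta(z)<s\}\le Cas^2R^{n+1}T$.
\item Let $\rho(z_0)>Kr$ and $|y|,|y'|\le r$. If $z=z_0\oplus y$ and $z'=z_0\oplus y'$ belong to
$W$, then $|\delta(z)-\delta(z')|\le s_0/2$.
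\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $W_s=W\cap\{\rho<2s\}$. By (F2), $\mes W_s\le Cs^2R^nT$. If $\delta(z)<s$, then
$\rho(\Phi^\tau z)<s$ for some $|\tau|<as$. The point $q$ moves with speed at most $2R$. So the
trajectory stays in $W_s$ during an interval of length $s/2R\le as$ which is adjacent to this
moment and contained in $(0,T)$. Therefore
\[
\frac{s}{2R}\le\int_{-2as}^{2as}1_{W_s}(\Phi^\tau z)\,d\tau ,
\]
where the integrand is zero if $t+\tau\notin(0,T)$. Integrating over $z$ and using the invariance
of the measure, we get $\mes\{\delta<s\}\le8aR\mes W_s$.

(b) Initially the positions of $z$ and $z'$ are at most $2r$ apart. Follow both trajectories,
forward or backward. As long as $\rho>4Kr$ on the first one, the chart at its current position
unfolds them to parallel lines. Their separation in $x$ has constant length at most $2r$, since a
change of chart at most applies $O$ to it. So during this time the positions stay at most $2r$
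apart.

Given $\tau$, let $\tau'$ be the first moment on the way from $0$ to $\tau$ at which
$\rho(\Phi^{\tau'}z)\le4Kr$, and let $\tau'=\tau$ if there is none. Then $|\tau'|\le|\tau|$ and
\[
\rho(\Phi^{\tau'}z')\le\rho(\Phi^{\tau'}z)+2r\le\rho(\Phi^\tau z)+(4K+2)r .
\]
Hence $\delta(z')\le\delta(z)+s_0/2$. Now exchange $z$ and $z'$.
\end{proof}

\subsection{The logarithmic cutoff.}\label{ss_cutoff}
By Lemma \ref{l_clear}(a), $\delta$ behaves like the distance to a set of codimension two. Such a
set can be cut out at a small cost in Dirichlet energy.

\begin{proof}[Proof of Lemma \ref{l_approx}]
Let $\chi(s)=M^{-1}\ln(s/s_0)$ for $s_0\le s\le s_1$, with $\chi=0$ below $s_0$ and $\chi=1$ above
$s_1$. Let $\theta(t)$ equal $1$ on $[2,T-2]$, vanish outside $[1,T-1]$, and be linear in between.
On $W$ define
\[
h=\theta(t)\,\chi(\delta),\qquad g=\frac{1_{\{s_0<\delta<2s_1\}}}{M\delta},
\]
and set $h=g=0$ outside $W$. Both functions vanish where $\rho\le s_0$. We take $u=S_rh$.

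The interval $(s_0,2s_1)$ is covered by at most $CM$ intervals $[s,2s)$ with $s\le2s_1$. By Lemma
\ref{l_clear}(a), each of them contributes at most $CaR^{n+1}T/M^2$ to $\|g\|^2$. Thus
\begin{equation}\label{e_g}
\|g\|^2\le CaR^{n+1}T/M .
\end{equation}

\emph{The derivative along the flow.} On each trajectory, $h$ is either zero or the Lipschitz
function $\theta\chi(\delta)$. So in charts $Xh$ is a bounded function, and
$|Xh|\le|\theta'|f+g/a$ almost everywhere. The function $u$ vanishes where $\rho\le s_0-r$, in
particular near $\{\rho\le Kr\}$. Hence $Xu=S_rXh$ throughout, and $u$ is admissible and supported
in $|v|\le R+2L$. By \eqref{e_contract}, \eqref{e_g} and $aM\le T$,
\[
\|Xu\|^2\le CR^n+\frac{CR^{n+1}T}{aM}\le\frac{CR^{n+1}T}{aM}.
\]

\emph{The derivative in $x$.} Fix $z$ with $\rho(z)>Kr$. If none of the points $z\oplus y$,
$|y|\le r$, is in $W$, then $\nabla_xu(z)=0$. Otherwise let $\delta_0$ be the infimum of $\delta$
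over those which are. Differentiating the kernel gives
\[
\nabla_xu(z)=\theta\chi(\delta_0)\nabla_xS_rf(z)
-\theta\int_{z\oplus y\in W}\big(\chi(\delta(z\oplus y))-\chi(\delta_0)\big)\nabla\kappa_r(y)\,dy .
\]
Write $\delta=\delta(z\oplus y)$. By Lemma \ref{l_clear}(b), $\delta-s_0/2\le\delta_0\le\delta$. So
$\chi(\delta)=\chi(\delta_0)$ unless $s_0<\delta<2s_1$. In the latter case $\delta_0\ge\delta/2$,
and
\[
0\le\chi(\delta)-\chi(\delta_0)\le\frac{s_0}{2}\cdot\frac{2}{M\delta}=s_0\,g(z\oplus y).
\]
Since $s_0|\nabla\kappa_r|\le Cr^{-n}$, we obtain $|\nabla_xu|\le|\nabla_xS_rf|+C\bar S_rg$. By
Lemma \ref{l_scale}, \eqref{e_contract}, \eqref{e_param} and \eqref{e_g},
\[
\|\nabla_xu\|^2\le\frac{CR^nT}{r^2\ln T}+C\|g\|^2\le\frac{CaR^{n+1}T}{M}.
\]
This proves \eqref{e_norms}.

\emph{The mass.} At each time $u$ and $h$ have the same integral, and $0\le h\le f$. So the left
side of \eqref{e_mass} equals $\int(f-h)$, which is at most
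\[
4\mes Z+\mes\{\delta<s_1\}\le CR^n+Cas_1^2R^{n+1}T .
\]
Finally $as_1^2\le CMe^{2M}/\ln T=CMe^{-2M}\le C/M$, and \eqref{e_mass} follows.
\end{proof}

\section{Balls on a line. Growth of energy.}
\begin{proof}[Proof of Theorem \ref{t_balls}]
Almost every trajectory is regular for all time by Lemmas \ref{l_flat}, \ref{l_regular} and
\ref{l_blow}. Take $j=(\mu,p)$ from Proposition \ref{p_current} and fix a time $t$ which is not a
corner. Let $\bar j=(\bar\mu,\bar p)$ be the mean of $j$ over $Q_t$, and put
$\varepsilon(t)=\|\nabla_xj\|_{L^2(Q_t)}$. The table $Q_t$ is a fixed simplex dilated by
$\ell(t)$. So the Poincar\'e and trace inequalities give, uniformly in $t$,
\[
\|j-\bar j\|_{L^2(\partial Q_t)}\le C\varepsilon(t).
\]
By Proposition \ref{p_current}(a) it follows that $|\nu\cdot\bar p-c\bar\mu|\le C\varepsilon(t)$
for each of the $N+1$ faces of $Q_t$. On $N$ of them $c=0$, and their normals form a fixed basis of
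$\R^N$. Hence $|\bar p|\le C\varepsilon(t)$. On the last face $c=\sqrt{m_N}\,\dot\ell(t)$.
Therefore
\[
|\dot\ell(t)|\int_{Q_t}\mu\,dx\le C\varepsilon(t).
\]
Integrate in $t$ and use parts (b) and (c) of the proposition:
\[
T\,V(T)\mes Z(R,T)\le C\sqrt T\,\|\nabla_xj\|+\frac{CR^{N+1}T}{M}\le\frac{CR^{N+3/2}T}{\sqrt M}.
\]
This is \eqref{e_main}.

For (a), fix $R$ and let $T\to\infty$ along a sequence on which $V$ is bounded below. We find that
$\bigcap_TZ(R,T)$ is null, and we take the union over integers $R$.

For (b), define $T_k$ and $R_k$ by $\ln\ln T_k=2^k$ and $R_k^2/2=2^{\gamma(k+1)}$. Since
$\gamma(2N+3)<2$, estimate \eqref{e_main} shows that $\sum_k\mes Z(R_k,T_k)<\infty$. So almost
every initial condition is outside $Z(R_k,T_k)$ for all large $k$. For such $k$ and
$T_k\le T\le T_{k+1}$ we have $\max_{t\le T}E(t)>2^{\gamma(k+1)}\ge(\ln\ln T)^\gamma$.
\end{proof}

\section{Polyhedral containers. Growth of energy.}
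\begin{proof}[Proof of Theorem \ref{t_poly}]
It suffices to prove the last assertion, since in the connected case we can take $I=(0,1)$. Let
$U$ be one of the finitely many components of $\Omega\cap\{t\in I\}$. Its closure can be divided
into finitely many convex polytopes, any two of which are joined by a chain of common facets. So
the Poincar\'e and trace inequalities hold on $U$.

Let $j=(\mu,p)\in H^1(U)$ satisfy $\nu\cdot p=c\mu$ on the walls, and let $(\bar\mu,\bar p)$ be its
mean over $U$. As before, $|\nu\cdot\bar p-c\bar\mu|\le C\|\nabla_{t,x}j\|_{L^2(U)}$ for each face
of $U$. Since $U$ is not inertial, the linear forms $\nu\cdot p-c\mu$ have no common zero with
$\mu\ne0$. Hence the form $\mu$ is a linear combination of them, and
\[
\Big|\int_U\mu\,dq\Big|\le C\|\nabla_{t,x}j\|_{L^2(U)} .
\]
Apply this to the field of Proposition \ref{p_current}, on each $U$ and on its time translates by
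$0,1,\dots,\lfloor T\rfloor-1$. Summing, and using the Cauchy--Schwarz inequality, we get
\[
|I|\,\lfloor T\rfloor\mes Z(R,T)\le C\sqrt T\,\|\nabla_{t,x}j\|+\frac{CR^{n+1}T}{M}
\le\frac{CR^{n+5/2}T}{\sqrt M}.
\]
This is \eqref{e_poly}. Together with Lemma \ref{l_regular}, it shows that almost every trajectory
has unbounded speed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_gas}]
Rescale time so that the period is $1$, and let the $i$-th molecule occupy $x_i+K_i$. Two molecules
meet exactly when $x_k-x_i\in K_i-K_k$, and the last set is a polytope with nonempty interior. The
constraints imposed by the box are piecewise linear too. So in the coordinates $\sqrt{m_i}\,x_i$
the gas is a billiard in a periodic polyhedral container $\Omega$, with $n=dN$.

Choose an interval $I$ on which $\dot\ell$ is a positive constant. Let $U$ be a component of
$\Omega\cap\{t\in I\}$, and let $U_t$ be a generic nonempty time slice of it. On $\partial U_t$ we
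have $c>0$ where a molecule touches the piston and $c=0$ elsewhere. Translate all molecules
together towards the piston, starting from any point of $U_t$. This motion leaves $U_t$ through a
contact with the piston, so such contacts have positive area. Thus $\int_{\partial U_t}c>0$. On the
other hand $\int_{\partial U_t}\nu\cdot w=0$ for every constant $w$, by the divergence theorem.
Hence $U$ is not inertial, and Theorem \ref{t_poly} applies.
\end{proof}

\section{Generic walls and molecules.}
We use a category argument of the kind familiar from polygonal billiards \cite{ZK,KMS}.

\begin{proof}[Proof of Theorem \ref{t_generic}]
Fix a probability measure $\lambda$ equivalent to Lebesgue measure on the space of all positions
and velocities. Say that an initial condition \emph{reaches $k$} if its energy exceeds $k$ after
finitely many collisions, which are transversal and occur one at a time. Say that a system is
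\emph{$k$-good} if those of its initial conditions which do not reach $k$ have $\lambda$-measure
less than $1/k$. If a system is $k$-good for every $k$, then almost all its orbits are unbounded.

(a) Given a periodic $C^1$ function $\ell>0$, choose a nonconstant periodic zigzag $\ell_0$ with
$\ell-\ell_0$ and $\dot\ell-\dot\ell_0$ uniformly small. By Theorem \ref{t_balls} there is a
compact set $Y$ of initial conditions which reach $k$ along regular trajectories for $\ell_0$, such
that the other initial conditions have measure less than $1/2k$.

Each of these finite trajectories persists under a small change of the initial condition and a
uniformly small change of the wall, provided the velocity of the wall changes little near the
collisions with it. These collisions avoid the corners. So by compactness there is $\varepsilon>0$
such that all points of $Y$ reach $k$ for every $C^1$ wall $\tilde\ell$ which satisfies
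$|\tilde\ell-\ell_0|<\varepsilon$ everywhere, and $|\dot{\tilde\ell}-\dot\ell_0|<\varepsilon$ at
distance at least $\varepsilon$ from the corners. For small $\varepsilon$ the set of initial
conditions changes by measure less than $1/2k$, so these walls are $k$-good.

They form an open subset of $C^1$. It contains all fine mollifications of $\ell_0$, which are
$C^1$-close to $\ell$. Thus the $k$-good walls contain a dense open set, and we intersect over $k$.
By Lemma \ref{l_blow}, the resulting unbounded trajectories exist for all time.

(b) Tuples of polytopes are dense among tuples of convex bodies. Given a tuple of polytopes,
choose $Y$ as above, using Theorem \ref{t_gas}. At a regular collision of two molecules, their
relative position hits the interior of a facet of their difference body transversally. If the
bodies change little in the Hausdorff metric, then the point of impact changes little. By
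convexity, every supporting normal at the new point is close to the normal of that facet.
Collisions with the box depend continuously on the bodies as well, and so does the set of initial
conditions, in measure.

Hence all tuples of $C^1$ bodies in a neighborhood of the given tuple are $k$-good. The union of
these neighborhoods is open and dense. We intersect these unions over $k$, and then with the set of
tuples of strictly convex $C^1$ bodies, which is residual by a theorem of Klee \cite{K}.
\end{proof}

\section{Conclusions.}
We have shown that flat moving walls make the energy unbounded for almost every initial condition,
whatever the number of particles and their masses. Two features of the dynamics were used:
\begin{enumerate}[(i)]
\item away from the singular set, the motion unfolds to free flight by Galilean reflections;
\item the singular set has codimension two in space-time.
\end{enumerate}
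Several questions remain open. We prove that $\limsup E=\infty$, and we do not decide whether
typical orbits oscillate or escape. For many balls of generic masses one may expect
$E\to\infty$, at a rate much faster than ours. Curved walls destroy (i). For this reason round
molecules are not covered, although by Theorem \ref{t_generic} they can be approximated by $C^1$
molecules which are. For the same reason our method does not reach the curved wall motions of
\cite{dSD1}, and in particular it leaves open the existence of oscillatory orbits in their elliptic
regime.

\begin{thebibliography}{99}
\bibitem{dSD1} J. De Simoi, D. Dolgopyat, \emph{Dynamics of some piecewise smooth Fermi-Ulam
models}, Chaos 22 (2012), 026124.
\bibitem{dSD2} J. De Simoi, D. Dolgopyat, \emph{Dispersing Fermi-Ulam models}, arXiv:2003.00053.
\bibitem{DZ} C. Dong, J. Zhou, \emph{On the original Ulam's problem and its quantization},
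arXiv:2506.01684.
\bibitem{F} E. Fermi, \emph{On the origin of the cosmic radiation}, Phys. Rev. 75 (1949),
1169--1174.
\bibitem{FM} G. Forni, N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces},
preprint.
\bibitem{GRT} V. Gelfreich, V. Rom-Kedar, D. Turaev, \emph{Fermi acceleration and adiabatic
invariants for non-autonomous billiards}, Chaos 22 (2012), 033116.
\bibitem{GT} V. Gelfreich, D. Turaev, \emph{Fermi acceleration in non-autonomous billiards},
J. Phys. A 41 (2008), 212003.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, \emph{Regularity of the moments of
the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.
\bibitem{JLT} P.-E. Jabin, H.-Y. Lin, E. Tadmor, \emph{Commutator method for averaging lemmas},
Anal. PDE 15 (2022).
\bibitem{KZ} D. Karagulyan, J. Zhou, \emph{Exponential Fermi acceleration in a switching
billiard}, arXiv:2110.11530.
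\bibitem{KMS} S. Kerckhoff, H. Masur, J. Smillie, \emph{Ergodicity of billiard flows and quadratic
differentials}, Ann. of Math. 124 (1986), 293--311.
\bibitem{K} V. Klee, \emph{Some new results on smoothness and rotundity in normed linear spaces},
Math. Ann. 139 (1959), 51--63.
\bibitem{LL} S. Laederich, M. Levi, \emph{Invariant curves and time-dependent potentials}, Ergodic
Theory Dynam. Systems 11 (1991), 365--378.
\bibitem{OAI} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint,
September 2026, github.com/openai/math.
\bibitem{P} L. D. Pustyl'nikov, \emph{On Ulam's problem}, Theoret. and Math. Phys. 57 (1983).
\bibitem{U} S. Ulam, \emph{On some statistical properties of dynamical systems}, Proc. 4th Berkeley
Sympos. Math. Statist. and Prob., Vol. III (1961), 315--320.
\bibitem{ZK} A. Zemlyakov, A. Katok, \emph{Topological transitivity of billiards in polygons},
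Math. Notes 18 (1975), 760--764.
\bibitem{Z} V. Zharnitsky, \emph{Instability in Fermi-Ulam ping-pong problem}, Nonlinearity 11
(1998), 1481--1487.
\end{thebibliography}
\end{document}
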